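\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide,hyperref}

\newtheorem{btheorem}{Theorem}
\renewcommand{\thebtheorem}{\Alph{btheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\cdim}{\operatorname{cdim}}
\newcommand{\stabdim}{\operatorname{asdim}_s}
\newcommand{\Mcd}{\operatorname{cdim}_{\partial_M}}
\newcommand{\Mod}{\mathrm{Mod}(S)}
\newcommand{\teich}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\FP}{\mathrm{FP}_\infty}

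\title{The stable dimension of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The stable dimension of a group, introduced by Cordes and Hume, records how large the asymptotic dimension of a stable subset can be. We show that for every finitely generated group it exceeds by exactly one both the Morse capacity dimension and the largest dimension of a compact subset of the Morse boundary.

For the mapping class group of a surface of genus $g$ with $p$ punctures we prove that the stable dimension is at least $3g-3+p$; the previous lower bound was logarithmic. Equality holds whenever $g\leq 3$, and in higher genus the error is at most $g-3$.

We also show that the Morse boundary of the mapping class group is $(3g+p-5)$--connected, and we compute the dimension of ending lamination space in genus at most three.
\end{abstract}

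\section{Introduction}

A geodesic in a metric space is $N$--\textbf{Morse}, for a function $N$ called its gauge, if no $(K,C)$-quasi--geodesic joining two of its points strays further than $N(K,C)$ from it. A quasi--convex subset is \textbf{stable} if, for a single gauge $N$, any two of its points are the ends of an $N$--Morse geodesic. Stability goes back to Durham--Taylor \cite{DT15}, who identified the stable subgroups of a mapping class group with the convex cocompact subgroups of Farb--Mosher \cite{FM02}.

Cordes and Hume \cite{CH17} exhausted an arbitrary geodesic space by stable subsets, and for proper spaces they recovered the Morse boundary $\partial_M$ of \cite{Cor17} from the Gromov boundaries of these subsets. This led them to two quasi--isometry invariants. The \textbf{stable dimension} $\stabdim$ is the supremum of the asymptotic dimensions of stable subsets, and the \textbf{Morse capacity dimension} $\Mcd$ is the supremum of the capacity dimensions of their boundaries. They give the comparison $\stabdim-1\leq\Mcd\leq\stabdim$.

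For groups we sharpen this to an identity, and show that both invariants are topological. Write $\dim_c Z$ for the supremum of the covering dimensions of the compact subsets of a space $Z$, with $\dim\emptyset=-1$.

\begin{btheorem}\label{thm:A}
For every finitely generated group $G$,
\[
\stabdim(G)=\Mcd(G)+1=\dim_c(\partial_MG)+1.
\]
\end{btheorem}

For hyperbolic groups this is a theorem of Buyalo--Lebedeva \cite{BL07}, and our proof is a short application of their self--similarity criterion.
\medskip

Our main concern is the mapping class group $\Mod$ of an orientable surface $S$ of genus $g$ with $p$ punctures. We assume throughout that $3g-3+p\geq 2$. Cordes and Hume show that $\Mod$ and the Teichm\"uller space $\teich(S)$ have the same stable dimension. From work of Bestvina--Bromberg \cite{BB19} they deduce that it is at most $4g+p-3$ when $p>0$, and at most $4g-4$ when $p=0$. Their lower bound comes from the hyperbolic spaces of Leininger--Schleimer \cite{LS14}, and grows no faster than the logarithm of $3g-3+p$. We know of no later improvement of either bound.

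\begin{btheorem}\label{thm:B}
Let $S$ have genus $g$ and $p$ punctures. Then
\[
3g-3+p\ \leq\ \stabdim(\Mod)=\stabdim(\teich(S))\ \leq\ 3g-3+p+\max\{0,g-3\}.
\]
In particular, if $g\leq 3$ then the stable dimension is exactly $3g-3+p$.
\end{btheorem}

We expect the lower bound to be the exact value for every surface, but we do not prove this when $g\geq4$. Remark \ref{rem:open} says what is missing. Note that the upper bound is strictly less than the virtual cohomological dimension of $\Mod$ if $g\geq 3$, or if $g=2$ and $p\geq1$.

The lower bound starts from Gabai's work \cite{Gab14} on the space $\EL(S)$ of ending laminations, which is the boundary of the curve complex. His constructions give no control on Morse gauges. We obtain such control by reusing finitely many of his maps to build a self--map of a skeleton of the thick part of $\teich(S)$. This self--map has bounded displacement and moves every point outwards in the curve complex, so its orbits are uniformly Morse. The same map gives the following.

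\begin{btheorem}\label{thm:C}
The Morse boundary of $\Mod$ is $(3g+p-5)$--connected.
\end{btheorem}

Path--connectivity was proved for closed surfaces of sufficiently large genus by Chaika--Hensel \cite{ChH24}. They iterate a finite stock of model paths without backtracking, and our construction is a higher--dimensional relative of theirs. It is also modelled on the chain maps of Bieri--Renz \cite{BR88}.
\medskip

The upper bound is cohomological. Filling in a puncture lowers the relevant dimension by one, by an argument with trees. For closed surfaces we observe that Broaddus's generator of the Steinberg module \cite{Bro12} lies in the fixed set of a reflection. This fixed set has bounded image in the curve complex, and for $g\geq3$ it is large enough to kill the generator. We then pass from cohomology to dimension in the manner of Bestvina--Mess \cite{BM91}. The argument applies to the whole of $\EL(S)$.

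\begin{btheorem}\label{thm:D}
We have $3g-4+p\leq\dim\EL(S)\leq 3g-4+p+\max\{0,g-3\}$.
\end{btheorem}

Gabai \cite{Gab14} determined this dimension for punctured spheres, the case of five punctures being due to Hensel--Przytycki \cite{HP11}. For general surfaces he obtained the upper bounds $4g+p-4$ for $p>0$ and $4g-5$ for $p=0$. The new part of Theorem \ref{thm:D} is its upper bound in positive genus.

\section{Preliminaries}

\subsection{Stable subsets and the Morse boundary}

Let $G$ be a finitely generated group with a word metric, and let $G^{(N)}_e$ be the set of elements joined to the identity $e$ by an $N$--Morse geodesic. We use the following facts from \cite{Cor17,CH17}.

If two sides of a geodesic triangle are $N$--Morse, then the triangle is slim and the third side is Morse, with constants depending only on $N$. Each $G^{(N)}_e$ is stable, and every stable subset lies in one of them. A stable subset $Y$ is quasi--isometric to a proper geodesic hyperbolic space, and its compact boundary $\partial Y$ embeds in $\partial_MG$.

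Conversely, every compact subset of $\partial_MG$ lies in some $\partial Y$ \cite{CD19}. Thus $\dim_c(\partial_MG)$ is the supremum of $\dim\partial Y$ over stable subsets $Y$.

\subsection{Teichm\"uller space and the curve complex}

Put
\[
\xi=3g-3+p,\qquad n=\xi-1.
\]
Let $\Gamma=\Gamma(S)\leq\Mod$ consist of the classes which fix each puncture and act trivially on the mod $3$ homology of the closed surface obtained by filling the punctures. It is torsion--free and of finite index.

Let $\cC$ be the curve complex, with distances measured in its $1$--skeleton. It is hyperbolic, the map from $\teich=\teich(S)$ to $\cC$ which picks a systole is coarsely Lipschitz, and Teichm\"uller geodesics map to uniform unparametrised quasi--geodesics \cite{MM99}. Fix $\delta$ so that Gromov products in $\cC\cup\partial\cC$ satisfy
\[
(x\cdot z)_a\geq\min\{(x\cdot y)_a,(y\cdot z)_a\}-\delta .
\]
Fix a vertex $o\in\cC$ and, for each $z\in\partial\cC$, a ray $\gamma_z$ from $o$ to $z$ which is a geodesic up to a uniform additive error.

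Choose $\varepsilon>0$ so that closed geodesics of length at most $2\varepsilon$ are always simple and disjoint. Let $X\subset\teich$ be the set where the systole has length at least $\varepsilon$. We recall the standard retraction \cite{Iva02,JW10} in the form we need.

\begin{lemma}\label{lem:retract}
There is a deformation retraction $\varrho\colon\teich\to X$, equivariant under the extended mapping class group, such that every systole of $x$ is a systole of $\varrho(x)$. It maps $\teich\setminus X$ into $\partial X$.
\end{lemma}
\begin{proof}
The lengths $\ell_\alpha$ of disjoint curves have independent differentials. A partition of unity therefore gives an invariant vector field along which $\ell_\alpha$ has derivative $1$ whenever $\ell_\alpha\leq2\varepsilon$. Flow each point outside $X$ until it reaches $X$.
\end{proof}

So $X$ is a contractible $2\xi$--manifold with boundary, on which $\Gamma$ acts freely, cocompactly and preserving orientation. Give $X$ an invariant triangulation and an invariant path metric $d_X$, and identify it with $\Mod$ up to quasi--isometry.

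Choose a systole $\pi(x)$ of each $x\in X$, equivariantly under $\Gamma$, and set $d(x,y)=d_\cC(\pi(x),\pi(y))$. We omit $\pi$ from distances and Gromov products in $\cC$.

\begin{lemma}\label{lem:straight}
For every $R$ there is an $R'$ such that each compact subset of $X$ of $d$--diameter at most $R$ contracts inside a set of $d$--diameter at most $R'$.

Consequently, one can assign to each tuple $(v_0,\dots,v_k)$ of vertices of $X$ a cellular map $[v_0,\dots,v_k]\colon\Delta^k\to X^{(k)}$ with the following properties. The assignment is $\Gamma$--equivariant, compatible with faces and constant on constant tuples. The $d$--diameter of the image is bounded in terms of $k$ and the $d$--diameter of the tuple.
\end{lemma}
\begin{proof}
Cone the compact set to one of its points along Teichm\"uller geodesics, and apply $\varrho$. The second statement follows by induction on $k$ and cellular approximation, making one choice for each $\Gamma$--orbit of tuples.
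\end{proof}

We call this procedure \textbf{straightening}. Morse geodesics are recognised by the next result; see \cite[Corollary 6.2]{ABD21} for this formulation.

\begin{theorem}[\cite{Beh06,DT15}]\label{thm:detect}
A quasi--geodesic in $\Mod$ is Morse if and only if its image in $\cC$ is a parametrised quasi--geodesic. Given the constants of the original quasi--geodesic, its Morse gauge and the constants of its image control each other.
\end{theorem}

In particular, a stable subset $Y\subset\Mod$ embeds quasi--isometrically in $\cC$, and $\partial Y$ is a compact subspace of $\partial\cC$.

\subsection{Ending laminations}

Klarreich \cite{Kla99} identified $\partial\cC$ with the space $\EL=\EL(S)$ of minimal filling laminations. A sequence converges to $\mu\in\EL$ exactly when every Hausdorff limit of a subsequence contains $\mu$.

Let $\PML\cong S^{2n+1}$ be the space of projective measured laminations, and let $\phi(x)$ be the support of $x\in\PML$. For $\mu\in\EL$, the set $\Delta_\mu=\phi^{-1}(\mu)$ is a linear simplex in a train track chart. It has dimension at most $n$, since the cone over it is isotropic for Thurston's symplectic form.

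Write $d_{PT}(L,L')$ for the least distance between the lifts of two laminations to the projectivised tangent bundle. A PL map to $\PML$ is \textbf{generic} if it is transverse to a certain countable family of polyhedra specified in \cite[\S2]{Gab14}.

\begin{theorem}[Gabai \cite{Gab14}]\label{thm:gabai}
The space $\EL$ is finite--dimensional, $(n-1)$--connected and locally $(n-1)$--connected. Moreover, let $K$ be a finite complex and let $\epsilon>0$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For every map $u\colon K\to\EL$ there is a generic PL map $h\colon K\to\PML$ such that each $h(t)$ is within $\epsilon$ of $\Delta_{u(t')}$ for some $t'$ within $\epsilon$ of $t$.
\item If $\dim K\leq n$ and $h\colon K\to\PML$ is a generic PL map, then there is a map $u\colon K\to\EL$ with $d_{PT}(u(t),\phi(h(t)))<\epsilon$ for all $t$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are Lemmas 13.1 and 13.2 in the arXiv version. We use them together with an elementary observation.

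\begin{lemma}\label{lem:limits}
Suppose that $x_i\to x$ in $\PML$, that $\mu_i,\mu\in\EL$, and that $d_{PT}(\phi(x_i),\mu_i)\to0$. Then $\mu_i\to\mu$ if and only if $x\in\Delta_\mu$.
\end{lemma}
\begin{proof}
Pass to any subsequence along which $\phi(x_i)$ and $\mu_i$ have Hausdorff limits $L$ and $L'$. These share a leaf, and $\phi(x)\subset L$. If a lamination contains $\mu$, then each of its leaves has $\mu$ in its closure, and $\mu$ is the only support of a transverse measure on it. So the conditions $x\in\Delta_\mu$, $\mu\subset L$ and $\mu\subset L'$ are equivalent.
\end{proof}

\section{Dimensions of the Morse boundary}

This section contains the proof of Theorem \ref{thm:A}. We need three results from dimension theory.
\begin{enumerate}[label=(\roman*)]
\item A proper geodesic hyperbolic space $Y$ has $\asdim Y\geq\dim\partial Y+1$ \cite{BS07}.
\item A visual hyperbolic space $Y$ has $\asdim Y\leq\cdim\partial Y+1$ \cite{Buy05}.
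\item Let $Z,Z'$ be metric spaces with $Z'$ compact. Suppose there is a $\lambda$ such that, for all large $R$, every subset of $Z$ of diameter at most $1/R$ admits a map to $Z'$ which multiplies distances by $R$ up to a factor $\lambda$. Then $\cdim Z\leq\dim Z'$ \cite[Theorem 1.1]{BL07}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If all stable subsets are bounded then the three quantities are zero. Otherwise, translating long Morse segments and passing to a limit gives a bi-infinite Morse geodesic $\ell$ through $e$.

Put $m=\dim_c(\partial_MG)$. By (i), $\stabdim(G)\geq m+1$. It remains to prove that $\Mcd(G)\leq m$ and that $\stabdim(G)\leq\Mcd(G)+1$.

Let $Y\ni e$ be stable with gauge $N$. Give $\partial Y$ and $\partial G^{(N)}_e$ visual metrics with the same parameter $\kappa$. Suppose $A\subset\partial Y$ has diameter at most $1/R$, and put $t=\kappa^{-1}\log R$. Choose $y\in Y$ uniformly close to the point at time $t$ on a ray from $e$ to a point of $A$. Up to a uniform error,
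\[
(y^{-1}a\cdot y^{-1}b)_e=(a\cdot b)_y=(a\cdot b)_e-t\qquad(a,b\in A).
\]
Since $y^{-1}Y\subset G^{(N)}_e$, translation by $y^{-1}$ is a map of the kind required in (iii). Thus $\cdim\partial Y\leq\dim\partial G^{(N)}_e\leq m$.

Next, for $y\in Y$, the triangles spanned by $e$, $y$ and a point of $y\ell$ are uniformly slim and have uniformly Morse sides. One of the two halves of $y\ell$ therefore has uniformly bounded Gromov product with $e$ at $y$. Hence, for some gauge $N'$, the set $Y$ lies in a bounded neighbourhood of the union $Y'$ of the $N'$--Morse rays from $e$. The set $Y'$ is stable and visual, so (ii) gives $\asdim Y\leq\cdim\partial Y'+1\leq\Mcd(G)+1$.
\end{proof}

\section{Mapping class groups: the lower bound}

Here we prove Theorem \ref{thm:C} and the lower bounds in Theorems \ref{thm:B} and \ref{thm:D}.

\subsection{Avoiding a point}

\begin{lemma}\label{lem:avoid}
For every $\eta\in\EL$, the space $\EL\setminus\{\eta\}$ is $(n-1)$--connected.
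\end{lemma}
\begin{proof}
Let $k\leq n$. A map from $\partial B^k$ to $\EL\setminus\{\eta\}$ extends to a map $u\colon B^k\to\EL$. Let $h_i$ be given by Theorem \ref{thm:gabai}(1) with $\epsilon=1/i$. Since $k+\dim\Delta_\eta<2n+1$, we may perturb $h_i$ by less than $1/i$ to a generic PL map which misses $\Delta_\eta$.

Let $u_i$ be obtained from $h_i$ by Theorem \ref{thm:gabai}(2), with $\epsilon=\epsilon_i\leq1/i$. The image of $h_i$ is compact and misses $\Delta_\eta$. So by Lemma \ref{lem:limits}, $u_i$ misses $\eta$ if $\epsilon_i$ is small enough.

If $t_i\to t$ in $B^k$, then Lemma \ref{lem:limits} shows first that every accumulation point of $h_i(t_i)$ lies in $\Delta_{u(t)}$, and then that $u_i(t_i)\to u(t)$. Hence $u_i\to u$ uniformly. By local $(n-1)$--connectivity, for large $i$ the restrictions of $u_i$ and $u$ to $\partial B^k$ are homotopic in $\EL\setminus\{\eta\}$.
\end{proof}

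By the extension theorem of Kuratowski and Dugundji \cite{Dug58}, it follows that any map to $\EL\setminus\{\eta\}$, or to $\EL$, from a closed subset of a compact metric space of dimension at most $n$ extends over that space.

\begin{proposition}\label{prop:compact}
The space $\EL$ contains a compact set of dimension $n$.
\end{proposition}
\begin{proof}
Let $m=\dim_c\EL$. It is finite, and $m\geq1$ because $\EL$ contains an arc. A compactum of finite dimension has closed subsets of all smaller dimensions, so it suffices to rule out $m\leq n-1$. Suppose this holds. We use integral \v{C}ech cohomology.

Choose a compact $K\subset\EL$ and a closed $A\subset K$ with $H^m_c(K\setminus A)=H^m(K,A)\neq0$. As $\dim K\leq m$, the Mayer--Vietoris sequence shows that a class in $H^m_c$ of an open subset of $K$ is a finite sum of classes coming from arbitrarily small, relatively compact open subsets. Applying this repeatedly, we find nested open sets $U_i\subset K\setminus A$, shrinking to a point $\eta\in K\setminus A$, and classes $c_i\in H^m_c(U_i)$ with non-zero image in $H^m_c(K\setminus A)$.

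Extend the inclusion of $A$ to a map $\psi\colon K\to\EL\setminus\{\eta\}$, and choose $i$ so that $U_i$ misses $\psi(K)$. Then $U_i$ is open in $K'=K\cup\psi(K)$, so $c_i$ defines a class $c\in H^m(K')$.

Map the double $K\cup_AK$ to $K'$ by the inclusion on the first copy and by $\psi$ on the second. The pull--back of $c$ is the image of $c_i$ under $H^m_c(K\setminus A)\to H^m(K\cup_AK)$, where $K\setminus A$ lies in the first copy. This last map is injective, because the double retracts onto the second copy. Hence $c\neq0$.

The cone on $K'$ has dimension at most $n$, so $K'$ contracts inside a compact set $K''\subset\EL$. The restriction $H^m(K'')\to H^m(K')$ is then zero. It is also onto, since $\dim K''\leq m$. This is a contradiction.
\end{proof}

\subsection{Pushing to infinity}

We first choose, at each point of $X^{(n)}$, a direction which leads away from $o$. The group $\Gamma$ acts on pairs $(\sigma,u)$, where $\sigma$ is a simplex of $X$ and $u\colon\sigma\to\EL$ is a map.

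\begin{lemma}\label{lem:forward}
There are a continuous map $f\colon X^{(n)}\to\EL$ and a constant $D$ such that $(o\cdot f(x))_x\leq D$ for all $x$, and the pairs $(\sigma,f|_\sigma)$ fall into finitely many $\Gamma$--orbits.
\end{lemma}
\begin{proof}
Suppose $f$ has been defined on the $(k-1)$--skeleton, where $0\leq k\leq n$. The pairs $(\sigma,f|_{\partial\sigma})$ with $\dim\sigma=k$ fall into finitely many orbits. Fix a representative $(\sigma,u)$ of one of them, and base all Gromov products at a point of $\sigma$.

An element of $\Gamma$ which takes another pair in this orbit to $(\sigma,u)$ takes $o$ to a vertex $o'$ satisfying
\begin{equation}\label{eq:back}
(o'\cdot\lambda')\leq D'\quad\text{for all }\lambda'\in u(\partial\sigma),
\end{equation}
where $D'$ is uniform. So it suffices to find a constant $D''$ and finitely many extensions of $u$ over $\sigma$ with this property: for each $o'$ satisfying \eqref{eq:back}, one of the extensions has $(o'\cdot\lambda)\leq D''$ for all $\lambda$ in its image.

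Let $u_0$ be any extension, and let $K$ be the closure of
\[
\{\lambda\in u_0(\sigma) \mid (\lambda\cdot\lambda')\leq D'+\delta\text{ for all }\lambda'\in u(\partial\sigma)\}.
\]
This is compact and disjoint from $u(\partial\sigma)$. For $\eta\in K$, Lemma \ref{lem:avoid} gives an extension $u_\eta$ which misses $\eta$. Let $D_\eta$ bound $(\eta\cdot\lambda)$ for $\lambda$ in its image. The set $O_\eta=\{\lambda\mid(\lambda\cdot\eta)>D_\eta+2\delta\}$ is a neighbourhood of $\eta$. Choose a finite set $F\subset K$ such that the $O_\eta$ with $\eta\in F$ cover $K$, and let $D''$ exceed $D'+2\delta$ and all the $D_\eta+2\delta$ with $\eta\in F$.

Suppose $u_0$ does not work for $o'$, so that $(o'\cdot\lambda)>D''$ for some $\lambda\in u_0(\sigma)$. By \eqref{eq:back} and hyperbolicity, $\lambda\in K$. Thus $\lambda\in O_\eta$ for some $\eta\in F$, and $(o'\cdot\eta)>D_\eta+\delta$. Hyperbolicity now bounds the Gromov product of $o'$ with each point of $u_\eta(\sigma)$ by $D_\eta+\delta$. So $u_\eta$ works.
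\end{proof}

\begin{proposition}\label{prop:push}
There are a continuous map $\Psi\colon X^{(n)}\to\EL$ and a constant $C$ such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $(x\cdot\Psi(x))_o\geq d(o,x)-C$ for all $x$;
\item if $B\subset X^{(n)}$ lies within bounded $d_X$--distance of a stable subset, then $\Psi(B)$ is contained in the boundary of a stable subset.
\end{enumerate}
\end{proposition}
\begin{proof}
We first build a continuous map $\Phi\colon X^{(n)}\to X^{(n)}$ and a constant $L$ with
\begin{equation}\label{eq:push}
d_X(x,\Phi(x))\leq L,\qquad d(o,\Phi(x))\geq d(o,x)+1.
\end{equation}
Let $f$ be as in Lemma \ref{lem:forward}, and let $t$ be large. In the next two paragraphs ``uniform'' means independent of $t$.

Since the pairs $(\sigma,f|_\sigma)$ fall into finitely many orbits, there is an iterated barycentric subdivision of $X^{(n)}$ such that $(f(x)\cdot f(x'))_x\geq t$ whenever $x,x'$ lie in one of its simplices. For each vertex $v$ of the subdivision, choose a vertex $\Phi(v)$ of $X$ which is uniformly $d$--close to the point at distance $t$ along a ray from $\pi(v)$ to $f(v)$. Make this choice an equivariant function of the pair $(v,f(v))$. As $(o\cdot f(v))_v\leq D$, the difference $d(o,\Phi(v))-d(o,v)$ equals $t$ up to a uniform error.

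The vertices of each small simplex have a canonical order, and their images have uniformly bounded $d$--diameter. Extend $\Phi$ by straightening. The image of each small simplex still has uniformly bounded $d$--diameter, so the second part of \eqref{eq:push} holds once $t$ is large enough. Fix such a $t$. The restrictions of $\Phi$ to small simplices fall into finitely many $\Gamma$--orbits, which gives the first part.

Now put $x_j=\Phi^j(x)$. By \eqref{eq:push}, $d(x_i,x_j)\geq|i-j|$. So the sequence $(x_j)$ is a quasi--geodesic both in $X$ and in $\cC$, with constants independent of $x$. Let $\Psi(x)\in\EL$ be its limit.

We have $(x_j\cdot x_{j+1})_o\geq d(o,x)+j-C'$ for a constant $C'$, and summing a geometric series in a visual metric gives (1). Applied to $x_j$, statement (1) gives $(\Phi^j(x)\cdot\Psi(x))_o\geq j-C$. Since each $\Phi^j$ is continuous, so is $\Psi$.

By Theorem \ref{thm:detect} the sequences $(x_j)$ are uniformly Morse. Their initial points $x\in B$ are joined to $e$ by uniformly Morse geodesics. By the triangle property, all these sequences lie within a bounded distance of a single $\Mod^{(N)}_e$. This proves (2).
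\end{proof}

\subsection{Dimension and connectivity}

\begin{proof}[Proof of the lower bounds in Theorems \ref{thm:B} and \ref{thm:D}]
Let $K\subset\EL$ be compact of dimension $n$, as in Proposition \ref{prop:compact}. Its existence is already the lower bound in Theorem \ref{thm:D}.

Given $t$, take a finite open cover of $K$, of multiplicity at most $n+1$, by sets in which all Gromov products at $o$ are at least $t$. For each member $U$ choose $z_U\in U$ and a vertex of $X$ uniformly $d$--close to $\gamma_{z_U}(t)$. Mapping $K$ to the nerve and straightening gives a map $u_t\colon K\to X^{(n)}$ such that $u_t(z)$ is uniformly $d$--close to $\gamma_z(t)$ for all $z$.

By Proposition \ref{prop:push}(1), the maps $\Psi u_t$ converge uniformly to the inclusion of $K$ as $t\to\infty$. If all their images had dimension less than $n$, then pulling back fine covers would give arbitrarily fine covers of $K$ of multiplicity at most $n$, which is impossible. So $\dim\Psi u_t(K)\geq n$ for some $t$.

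Since $u_t(K)$ is compact, Proposition \ref{prop:push}(2) puts $\Psi u_t(K)$ in the boundary of a stable subset. Theorem \ref{thm:A} now gives $\stabdim(\Mod)\geq n+1=\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $u\colon S^k\to\partial_M\Mod$ be continuous, with $k\leq n-1=3g+p-5$. Its image lies in $\partial Y$ for some stable $Y\ni e$.

Triangulate $S^k\times[0,\infty)$ so that each simplex lies in a slab $S^k\times[j,j+1]$ and projects to a set whose image under $u$ has all Gromov products in $Y$ at least $j$. Send a vertex $(y,t)$ to a vertex of $X$ near the point at time $t$ on a ray from $e$ to $u(y)$, using a single vertex of $X$ for $t=0$.

The resulting tuples have bounded $d_X$--diameter, so they fall into finitely many $\Gamma$--orbits. Straightening therefore gives a map $F\colon S^k\times[0,\infty)\to X^{(n)}$ which is constant at $t=0$ and stays within bounded $d_X$--distance of $Y$. Moreover $\pi F(y,t)\to u(y)$ uniformly as $t\to\infty$.

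By Proposition \ref{prop:push}, $\Psi F$ extends $u$ to a continuous map from the ball to the boundary of a stable subset. That boundary embeds in $\partial_M\Mod$.
\end{proof}

\section{Mapping class groups: the upper bound}

It remains to prove the upper bounds in Theorems \ref{thm:B} and \ref{thm:D}. Put
\[
r=r(S)=\xi+\max\{0,g-3\}.
\]

\begin{definition}
A subgroup of $\Gamma$ is \textbf{reducible} if it preserves a non-empty multicurve. A $\Gamma$--module $M$ is \textbf{admissible} if $H^j(H;M)=0$ for all $j\geq1$ and all reducible subgroups $H\leq\Gamma$ of type $\FP$.
\end{definition}

\begin{theorem}\label{thm:vanish}
If $M$ is admissible, then $H^k(\Gamma;M)=0$ for all $k>r(S)$.
\end{theorem}

By Harer's theorem \cite{Har86}, the cohomological dimension of $\Gamma$ is $p-3$ if $g=0$, is $p$ if $g=1$, and is $4g-5$ if $g\geq2$ and $p=0$. This proves the theorem when $g\leq1$ and when $S$ is closed of genus $2$. For closed surfaces of genus $g\geq3$ we have $r=4g-6$, and only the degree $4g-5$ remains. The next two lemmas therefore complete the proof.

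\subsection{Punctures}

\begin{lemma}\label{lem:birman}
Suppose $g\geq2$ and $p\geq1$, and let $\bar S$ be obtained from $S$ by filling in one puncture. If Theorem \ref{thm:vanish} holds for $\bar S$, then it holds for $S$.
\end{lemma}
\begin{proof}
Consider the Birman sequence $1\to\Pi\to\Gamma\to\bar\Gamma\to1$, where $\Pi=\pi_1(\bar S)$ and $\bar\Gamma=\Gamma(\bar S)$. Let $\bar H\leq\bar\Gamma$ be a subgroup of type $\FP$, possibly trivial, which preserves a multicurve $\bar\sigma$. Let $H$ be its preimage in $\Gamma$.

The group $H$ acts on the Bass--Serre tree of the splitting of $\Pi$ along $\bar\sigma$. The vertices of this tree correspond to the multicurves in $S$ which become $\bar\sigma$, without duplication of components, when the puncture is filled. Adjacent vertices give disjoint multicurves; see \cite{KLS09}. So the stabilisers of vertices and edges are reducible. Each is an extension of a finite index subgroup of $\bar H$ by a finitely generated free group, and so is of type $\FP$. The Mayer--Vietoris sequence of the action gives
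\begin{equation}\label{eq:tree}
H^j(H;M)=0\qquad(j\geq2).
\end{equation}

Embed $M$ in a coinduced $\Gamma$--module, with quotient $Q$. Then $H^j(-;Q)=H^{j+1}(-;M)$ on all subgroups of $\Gamma$, for $j\geq1$. Taking $\bar H$ trivial in \eqref{eq:tree} shows that $H^j(\Pi;Q)=0$ for $j\geq1$. The Hochschild--Serre spectral sequence then gives, for $j\geq1$,
\[
H^j(\bar H;Q^\Pi)=H^j(H;Q)=H^{j+1}(H;M)=0 .
\]
Thus $Q^\Pi$ is an admissible $\bar\Gamma$--module. In the same way $H^k(\Gamma;M)=H^{k-1}(\bar\Gamma;Q^\Pi)$ for $k\geq2$, and this vanishes when $k>r(\bar S)+1=r(S)$.
\end{proof}

\subsection{Reflections}

Let $S$ be closed. Then $\partial X\simeq\cC$ is homotopy equivalent to a wedge of $(2g-2)$--spheres \cite{Har86,Iva02}, and the \textbf{Steinberg module} is
\[
\St=H_{2g-1}(X,\partial X)=H_{2g-2}(\cC).
\]
We describe the equivalence. For a multicurve $\sigma$, the set $\teich_\sigma$ on which all components of $\sigma$ have length at most $\varepsilon$ is Weil--Petersson convex \cite{Wol87}. Map the barycentric subdivision of $\cC$ to $\teich$ so that each simplex $\sigma_0\subset\dots\subset\sigma_k$ lands in $\teich_{\sigma_0}$, and compose with $\varrho$.

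A \textbf{chain} is a sequence of curves $c=(c_1,\dots,c_{2g})$ in which consecutive curves meet once and all other pairs are disjoint. For a non-empty proper subset $I\subset\{1,\dots,2g\}$, let $Y_I$ be the proper subsurface filled by the $c_i$ with $i\in I$. Let $\cC_I\subset\cC$ be spanned by the curves having intersection number zero with all these $c_i$. This subcomplex is a cone, with apex any essential component of $\partial Y_I$.

Hence there is a unique homotopy class of maps from the barycentric subdivision of $\partial\Delta^{2g-1}$ to $\cC$ taking each simplex $I_0\subset\dots\subset I_k$ into $\cC_{I_0}$. It defines a class $\Sigma(c)\in\St$.

\begin{theorem}[{Broaddus \cite[Theorem 4.2]{Bro12}}]\label{thm:broaddus}
The classes $\Sigma(c)$ span $\St$.
\end{theorem}

Broaddus states this in terms of arcs; see also \cite[\S2]{CFP12}. His generator of $\St$ as a $\Mod$--module is the boundary of the simplex spanned by $2g$ based loops, whose chords at the base point cross in the pattern of a path. These loops are isotopic to a chain $c$. Harer's equivalence from the complex of non-filling arc systems to $\cC$ takes boundaries of regular neighbourhoods, so it is carried by the complexes $\cC_I$. The generator is therefore $\pm\Sigma(c)$.

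\begin{lemma}\label{lem:real}
If $S$ is closed of genus $g\geq3$ and $M$ is admissible, then $H^{4g-5}(\Gamma;M)=0$.
\end{lemma}
\begin{proof}
By Poincar\'e--Lefschetz duality in dimension $6g-6$,
\[
H^{4g-5}(\Gamma;M)\cong H_{2g-1}(X/\Gamma,\partial X/\Gamma;M)\cong(\St\otimes M)_\Gamma .
\]
By Theorem \ref{thm:broaddus}, it suffices to show that $\Sigma(c)\otimes m$ vanishes in this group for each chain $c$ and each $m\in M$.

Any two chains differ by a homeomorphism. So we may identify $S$ with the curve $y^2=\prod_{j=1}^{2g+2}(x-j)$ in such a way that $c_i$ is the preimage of $[i,i+1]$. Complex conjugation is an orientation--reversing involution $\iota$ which preserves every $c_i$. Its fixed set in $S$ is a non-empty multicurve.

Since $\iota$ acts antiholomorphically on $\teich$, its fixed set $\teich^\iota$ is a manifold of real dimension $3g-3$. It is convex, hence contractible. The flow in Lemma \ref{lem:retract} preserves $\teich^\iota$ and crosses $\partial X$ transversely. So $X^\iota$ is a contractible $(3g-3)$--manifold with boundary $X^\iota\cap\partial X$.

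The centraliser of $\iota$ in $\Gamma$ acts freely and cocompactly on $X^\iota$. Let $\Lambda$ be the subgroup, of index at most two, which preserves the orientation of $X^\iota$. It is of type $\FP$. It is also reducible, because it preserves the multicurve fixed by $\iota$. Duality now gives
\begin{equation}\label{eq:real}
H_{2g-1}(X^\iota/\Lambda,\partial X^\iota/\Lambda;M)\cong H^{g-2}(\Lambda;M)=0,
\end{equation}
as $g-2\geq1$.

We claim that $\Sigma(c)$ comes from $H_{2g-1}(X^\iota,\partial X^\iota)$. Send a flag $I_0\subset\dots\subset I_k$ to the union of the essential components of $\partial Y_{I_0},\dots,\partial Y_{I_k}$. The subsurfaces are nested and $\iota$--invariant, so this union is an $\iota$--invariant multicurve, and it lies in $\cC_{I_0}$. Thus $\Sigma(c)$ is represented by a sphere in the poset of $\iota$--invariant multicurves.

For such a multicurve $\sigma$, the set $\teich_\sigma\cap\teich^\iota$ is convex. It is non-empty, as one sees by pinching $\sigma$ symmetrically. So the equivalence $\cC\to\partial X$ can be chosen to send this poset into $\partial X^\iota$. The resulting sphere bounds in the contractible space $X^\iota$, which proves the claim.

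Therefore $\Sigma(c)\otimes m$ is in the image of the group \eqref{eq:real}, and so it vanishes.
\end{proof}

\subsection{From cohomology to dimension}

\begin{proposition}\label{prop:dim}
We have $\dim\EL\leq r-1$.
\end{proposition}
\begin{proof}
\emph{Step 1.} Let $C_*$ be the integral simplicial chain complex of $X$. Call a homomorphism between its chain groups \emph{bounded} if it sends each simplex to a chain supported within a uniformly bounded $d$--distance of that simplex. We find a bounded $h\colon C_r\to C_{r+1}$ with $\partial h\partial=\partial$.

Put $B=\partial C_{r+1}$ and fix $x_0\in X$. Let $M$ be the group of functions $\theta\colon\Gamma\to B$ such that $\theta(a)$ is supported within a bounded $d$--distance of $ax_0$, the bound being independent of $a$. Let $\Gamma$ act by $(a'\theta)(a)=\theta(aa')$.

Suppose $H\leq\Gamma$ is of type $\FP$ and preserves a multicurve $\sigma$. Then $M$ is the increasing union of the $H$--modules
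\[
M_s=\{\theta\mid\pi(\operatorname{supp}\theta(a))\text{ lies within $s$ of }a\sigma\text{ for all }a\}.
\]
The condition on $\theta(a)$ depends only on the coset $aH$, so $M_s$ is a product of $H$--modules coinduced from the trivial group. The cohomology of $H$ commutes with direct limits. Hence $M$ is admissible.

Since $X/\Gamma$ is compact, evaluation at $1\in\Gamma$ identifies $\operatorname{Hom}_\Gamma(C_*,M)$ with the complex of bounded homomorphisms $C_*\to B$. The map $\partial\colon C_{r+1}\to B$ is a cocycle in this complex. By Theorem \ref{thm:vanish} it equals $\beta\partial$ for some bounded $\beta\colon C_r\to B$. Filling the cycle $\beta(y)$ by Lemma \ref{lem:straight}, for each $r$--simplex $y$, gives $h$.
\medskip

\emph{Step 2.} Give $V=\EL\times\N$ the pseudo--metric pulled back from $\cC$ by $(z,i)\mapsto\gamma_z(i)$. A $k$--simplex of $V$ will mean any $(k+1)$--tuple of points.

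Every vertex of $\cC$ is uniformly close to a translate of a fixed bi-infinite quasi--geodesic, and hence to one of the rays $\gamma_z$. So $V$ is quasi--isometric to $(X,d)$. Straightening gives a chain map $\tau$ from the chains of $V$ to $C_*$. A coarse inverse, with an ordering of the vertices of $X$, gives a chain map $\kappa$ in the other direction. By acyclic carriers, $\mathrm{id}-\kappa\tau=\partial k+k\partial$ for some $k$. Each of $\tau,\kappa,k$ moves a simplex by an amount bounded in terms of its dimension and diameter. The map $h'=\kappa h\tau+k$ on $r$--chains has the same property, and satisfies
\[
\partial h'\partial=\kappa\tau\partial+\partial k\partial=\partial .
\]

From now on Gromov products are based at $o$. Choose $R$ so that $(z,i)$ and $(z',i')$ are within $R$ of each other whenever $i,i'\in\{j,j+1\}$ and $(z\cdot z')\geq j$. Call a simplex \emph{small} if its diameter is at most $R$. Choose $s$ so that, for every small $r$--simplex $y$, the vertices of $h'(y)$ are within $s$ of $y$. Finally choose $m$ so that any two points $(z,i)$, $(z',i')$ within $2s+R$ of each other satisfy $|i-i'|<m$ and $(z\cdot z')\geq i-m$.
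\medskip

\emph{Step 3.} As $\EL$ is metrisable and finite--dimensional, Alexandroff's theorem reduces the proposition to showing that $H^r(\EL,A;\Z)=0$ for every closed subset $A$. We use Alexander--Spanier cohomology, and write $\mathrm{d}$ for the coboundary.

Represent a class by a normalised cochain $c$. By tautness, we may choose $c$ and an open cover $\cU$ with two properties. First, $\mathrm{d}c$ vanishes on tuples lying in a member of $\cU$. Second, $c$ vanishes on tuples lying in a member of $\cU$ which meets $A$.

Call $(z,i)\in V$ \emph{deep} if $i\geq m$ and the set $\{z'\mid(z\cdot z')\geq i-m\}$ lies in a member of $\cU$. Define an $r$--cochain $\tilde c$ on $V$ by
\[
\tilde c\big((z_0,i_0),\dots,(z_r,i_r)\big)=
\begin{cases}c(z_0,\dots,z_r)&\text{if $(z_0,i_0)$ is deep,}\\0&\text{otherwise.}\end{cases}
\]
Put $w=(\mathrm{d}\tilde c)\circ h'$. Since $\partial h'\partial=\partial$, the cochain $\tilde c-w$ is a cocycle.

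Suppose $y$ is small and $w(y)\neq0$. Then $\mathrm{d}\tilde c(x)\neq0$ for some simplex $x$ with all its vertices within $s$ of $y$. This $x$ must have a deep vertex, so the first coordinates of all the vertices of $x$ and $y$ lie in one $U\in\cU$. It follows that $U$ misses $A$, and that $x$ also has a vertex which is not deep. Therefore:
\begin{enumerate}[label=(\alph*)]
\item no vertex of $y$ has second coordinate $0$;
\item no vertex of $y$ has first coordinate in $A$;
\item $y$ is within $s$ of a point which is not deep.
\end{enumerate}
Every point of $\EL$ has a neighbourhood $O$ and an integer $N$ such that all points within $s$ of $O\times[N,\infty)$ are deep. Shrinking $O$, we may assume that Gromov products in $O$ are at least $N$.

For a tuple $\mathbf z=(z_0,\dots,z_l)$ in $\EL$, consider the prism
\[
P_i(\mathbf z)=\sum_{j=0}^l(-1)^j\big((z_0,i),\dots,(z_j,i),(z_j,i+1),\dots,(z_l,i+1)\big).
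\]
Define an $(r-1)$--cochain on $\EL$ by
\[
b(\mathbf z)=\sum_iw(P_i(\mathbf z)),
\]
summing over those $i$ which are smaller than all the Gromov products of entries of $\mathbf z$. The simplices involved are small. By (c) the sum is finite, and for tuples in $O$ it equals the sum over $i<N$. By (b), $b$ vanishes on tuples in $A$.

Now let $\mathbf z$ be an $(r+1)$--tuple in $O$, and evaluate the cocycle $\tilde c-w$ on the identity
\[
\sum_{i<N}\big(\partial P_i(\mathbf z)+P_i(\partial\mathbf z)\big)=(\mathbf z,N)-(\mathbf z,0).
\]
As $c$ is normalised, $\tilde c$ vanishes on prisms, so the left side gives $-\mathrm{d}b(\mathbf z)$. By (a) and (c), the right side gives $c(\mathbf z)$. Hence $c=-\mathrm{d}b$ locally, and the class of $c$ in $H^r(\EL,A;\Z)$ is zero.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{thm:B} and \ref{thm:D}]
Proposition \ref{prop:dim} is the upper bound in Theorem \ref{thm:D}. The boundary of each stable subset of $\Mod$ embeds in $\EL$, so $\dim_c(\partial_M\Mod)\leq r-1$. By Theorem \ref{thm:A}, $\stabdim(\Mod)\leq r$. The equality $\stabdim(\Mod)=\stabdim(\teich(S))$ is proved in \cite{CH17}.
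\end{proof}

\begin{remark}\label{rem:open}
The proofs of Lemma \ref{lem:birman} and Proposition \ref{prop:dim} do not use the particular value of $r$. So the lower bounds in Theorems \ref{thm:B} and \ref{thm:D} would be equalities in a genus $g\geq4$, for all $p$, if admissible modules for the closed surface of that genus also had no cohomology in degrees $3g-2,\dots,4g-6$. We have not been able to prove this.
\end{remark}

\end{document}
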